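\documentclass{article}
\usepackage{amsmath,amsfonts}

\newenvironment{proof}{{\bf Proof}:}{\vskip 5mm }

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}
\title{Jet differentials on an elliptic surface and their application to integral points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the number of integral points on an elliptic curve over a function
field of characteristic $0$. The known upper bounds are exponential in the
degree of the discriminant. We show that the number is bounded by a fixed
power of this degree. In particular, a minimal equation $y^2=x^3+Ax+B$ with
$A,B\in\mathbb{C}[t]$ of degree at most $d$, not both constant, has
$O(d^{800})$ solutions in $\mathbb{C}[t]$. The rank of the Mordell--Weil group
does not enter the estimate.

We also prove a subexponential bound for the number of $S$-integral points,
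uniformly in the curve and in $S$. It implies that any Weierstrass equation of
a non-constant curve, minimal or not, has at most
$\exp(O(d\log\log d/\log d))$ polynomial solutions. This is the analog over
$\mathbb{C}[t]$ of Schmidt's conjecture on integral points, for Weierstrass
equations.
\end{abstract}

\tableofcontents

\section{Introduction}

{\bf 1.1. Notation.} We fix an algebraically closed field $k$ of
characteristic $0$ and a smooth connected projective curve $C$ over $k$, of
genus $g$ and with function field $K$. Let $E$ be an elliptic curve over $K$,
let $\pi:V\to C$ be its relatively minimal model, and let $O\subset V$ be the
zero section. Put
$$n=\chi(\mathcal{O}_V),$$
so that $12n$ is the degree of the minimal discriminant. {\it We always assume
that $n\geq 1$.} For $K=k(t)$ this just means that $E$ is not a constant curve.
Isotrivial curves are allowed.

{\bf 1.2.} A nonzero point $P\in E(K)$ defines a section $\sigma_P:C\to V$. We
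call $b\in C$ a {\it pole} of $P$ if $\sigma_P(b)\in O$, and we denote by
$s(P)$ the number of poles, counted without multiplicities. For a finite set
$S\subset C$, the point $P$ is called {\it $S$-integral} if all its poles lie in
$S$. Equivalently, at every place outside $S$ the coordinates of $P$ on a
minimal Weierstrass equation are regular. We write $E_S$ for the set of
$S$-integral points.

{\bf 1.3.} Schmidt [Sch] conjectured that an equation of genus one with integer
coefficients of size at most $H$ has $O_{\varepsilon}(H^{\varepsilon})$ integer
solutions. Over $k[t]$ the degree $d$ of the coefficients plays the role of
$\log H$, and the corresponding assertion is that
\begin{equation}\label{weier}
y^2=x^3+Ax+B
\end{equation}
has $\exp(o(d))$ polynomial solutions, unless the curve is constant.

Hindry and Silverman [HS] proved Lang's conjecture over $K$: for fixed $g$ and
$|S|$, the number $|E_S|$ is at most exponential in the rank of $E(K)$. However,
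in characteristic $0$ the only known bounds on the rank are linear in $n$. Thus
their theorem gives a bound which is exponential in $n$. Our first result
replaces it by a polynomial one.

{\bf 1.4. Theorem A.} {\it There is an absolute constant $c$ with the following
property. If $s\geq 0$ is an integer and $n\geq 160000\,(2g+s+1)$, then
$$\#\{P\in E(K)\setminus\{0\}\;:\;s(P)\leq s\}\;\leq\; c\,n^{800}.$$}

Note that the positions of the poles are not fixed here, their orders are not
restricted, and their number may grow linearly with $n$.

{\bf 1.5. Corollary.} {\it There is an absolute constant $c$ such that, for all
$C$, $E$ and $S$,
$$|E_S|\leq c^{\,g+|S|+1}\,n^{800}.$$}

{\bf 1.6.} This estimate is still exponential in $|S|$. In particular, it is not
sufficient for the question of 1.3, because an equation may fail to be minimal
at many places. Our second result is subexponential in both parameters.

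{\bf Theorem B.} {\it Put $N=n+|S|$, and assume that $N\geq 3$. Then
$$|E_S|\leq \exp\Big(c(g)\,\frac{N\log\log N}{\log N}\Big),$$
where $c(g)$ depends only on $g$.}

{\bf 1.7. Corollary.} {\it Let $d\geq 3$ and let $A,B\in k[t]$ have degree at
most $d$. Assume that $4A^3+27B^2\neq 0$ and that the curve (\ref{weier}) is not
isomorphic over $k(t)$ to a curve defined over $k$. Then, with an absolute
constant $c$:

a) The equation (\ref{weier}) has at most $\exp(c\,d\log\log d/\log d)$
solutions in $k[t]$.

b) If there is no non-constant $u\in k[t]$ with $u^4\mid A$ and $u^6\mid B$, it
has at most $c\,d^{800}$ solutions in $k[t]$.}

For example, a non-constant polynomial of degree $d$ which is free of sixth
powers can be written in the form $y^2-x^3$ in at most $O(d^{800})$ ways.

{\bf 1.8.} The proof of Theorem A has two steps.

In the first step we show that all the points in question satisfy {\it one}
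algebraic differential equation, whose order and degree are bounded by absolute
constants. Up to multiples of $2g-2$, the logarithmic Chern numbers of the pair
$(V,O)$ are $c_1^2=n$ and $c_2=12n$. Their ratio does not depend on $E$. For
this reason the Riemann--Roch formula produces a logarithmic jet differential of
order $400$ on every such surface. We can also make it vanish along a fiber to
an order proportional to $n$. Its restriction to a section with few poles is
then zero.

In the second step we count solutions. A solution of the differential equation
is determined by a bounded number of initial values. The condition that it be a
rational point of height $O(n)$ is given by equations of degree $O(n^2)$ in
these values, and B\'ezout's theorem applies.

{\bf 1.9.} For Theorem B we blow up $V$ at points of the zero section, so as to
separate it from the $S$-integral sections. This leaves $c_1^2$ unchanged and
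increases $c_2$. The order of the differential equation grows, but slowly enough
as long as $n$ is larger than about $N/\log N$. For smaller $n$ the rank is
small, and a packing argument in the Mordell--Weil lattice suffices.

{\bf 1.10.} The closest earlier result is the theorem of [HS] recalled in 1.3.
Gillibert, Hallouin and Levin [GHL] obtained explicit bounds by $2$-descent;
these are also exponential. Helfgott and Venkatesh [HV] bounded the number of
integral points over number fields by a small power of the discriminant, and
Sedunova [Se] adapted their method to function fields over a finite field.

The use of jet differentials on a surface, together with the Riemann--Roch
computation behind Section 4, is due to Green and Griffiths [GG]. It extends the
work of Bogomolov [Bo] on symmetric differentials. The logarithmic version was
developed by Noguchi [No] and by Dethloff and Lu [DL]. B\'ezout's theorem on jet
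spaces was applied to counting points over function fields by Buium [Bu] and by
Hrushovski and Pillay [HP]; there the order of the jets grows with the rank.
Counting polynomial solutions of a differential equation by their initial values
is also familiar in coding theory [Ko]. The height estimate of Section 3 is the
classical one (see [Ma], [HS]).

{\bf 1.11.} We have not tried to optimize the exponent $800$. We do not know
whether the bound in Theorem B can be made polynomial. The method relies on a
derivation of $K$, and it gives no information over number fields.

\section{Elliptic surfaces and logarithmic jets}
This section collects the known results which we use.

{\bf 2.1. Invariants of $V$} (see [Sh]). There is a line bundle $\omega$ of
degree $n$ on $C$ such that $K_V=\pi^*(K_C\otimes\omega)$. The minimal
Weierstrass model of $E$ is given by sections $a_4$ of $\omega^4$ and $a_6$ of
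$\omega^6$. We have $O^2=-n$. The topological Euler characteristic of $V$ is
$12n$. It is the sum of the Euler characteristics of the singular fibers, and
each of these is at least the number of components of the fiber.

{\bf 2.2. The Mordell--Weil lattice} [Sh]. The group $E(K)$ is finitely
generated, of rank at most $h^{1,1}(V)-2=10n+2g-2$. The height pairing is
positive definite modulo torsion. For $P\neq 0$ we have
\begin{equation}\label{shioda}
\langle P,P\rangle\leq 2n+2(\sigma_P\cdot O),
\end{equation}
with equality if $\sigma_P$ meets the identity component of every fiber. Hence
the torsion subgroup embeds in the product of the component groups, and its
order is at most $2^{12n}$.

Since $E$ is not constant, on any fixed Weierstrass equation there are only
finitely many points of $E(K)$ whose coordinates have bounded degree
([Si], Theorem III.5.4).

In Section 8 we also need the following lower bound ([HS], Theorem 0.2). There
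is $\mu(g)>0$, depending only on $g$, such that every point of infinite order
satisfies
\begin{equation}\label{lang}
\langle P,P\rangle\geq\mu(g)\,n .
\end{equation}

{\bf 2.3. Logarithmic jet differentials} ([GG], [No], [DL]). Let $Y$ be a
smooth variety, $Z\subset Y$ a smooth divisor, possibly empty, and $r\geq 1$.
There is a sheaf of graded $\mathcal{O}_Y$-algebras
$$\bigoplus_{m\geq 0}\mathcal{J}_{r,m}(Y,Z)$$
with the following local description. If $\theta_1,\theta_2,\dots$ is a local
basis of $\Omega^1_Y(\log Z)$, it is the polynomial algebra in the variables
$d^{j-1}\theta_i$, $1\leq j\leq r$, where $d^{j-1}\theta_i$ has weight $j$. Here
$d$ is the formal total derivative; it obeys the Leibniz rule. We need two
properties of this construction.

a) The bundle $\mathcal{J}_{r,m}(Y,Z)$ has a natural filtration with graded
pieces
$$\mathrm{Sym}^{l_1}\Omega^1_Y(\log Z)\otimes\cdots\otimes
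\mathrm{Sym}^{l_r}\Omega^1_Y(\log Z),\qquad \sum_j j\,l_j=m .$$

b) A morphism $f:Y'\to Y$ with $f^{-1}(Z)\subset Z'$ set-theoretically induces a
filtered map $f^*\mathcal{J}_{r,m}(Y,Z)\to\mathcal{J}_{r,m}(Y',Z')$.

In particular, for a finite set $T\subset C$ and $m\geq 1$, the bundle
$\mathcal{J}_{r,m}(C,T)$ is a successive extension of line bundles
$K_C(T)^{\otimes l}$ with $1\leq l\leq m$.

{\bf 2.4. B\'ezout's inequality} ([HeS], Proposition 2.3). Let $W$ be a closed
subset of an affine space, and let $\deg W$ be the sum of the degrees of its
irreducible components. Then the common zero set on $W$ of any family of
polynomials of degree at most $\Delta$, where $\Delta\geq 1$, has at most
$\deg W\cdot\Delta^{\dim W}$ irreducible components.

\section{Heights of integral points}

{\bf 3.1.} Put $M=n+g$. By Riemann--Roch, $\omega$ has a nonzero rational
section $\eta$ with at most $g$ poles and at most $M$ zeros, counted with
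multiplicities. Put $A=a_4/\eta^4$ and $B=a_6/\eta^6$. We obtain an equation
(\ref{weier}) for $E$ with
$$\deg A\leq 4M,\qquad \deg B\leq 6M .$$
Here the degree of a function is the degree of its polar divisor. We fix this
equation, and write $x(P)$, $y(P)$ for the coordinates of a point.

Let $\Sigma\subset C$ consist of the zeros and poles of $\eta$ and the points of
bad reduction. Then $|\Sigma|\leq 13M$. Outside $\Sigma$ the coefficients of
(\ref{weier}) are regular and its discriminant is invertible.

\begin{lemma}\label{height}
There is an absolute constant $c_1$ such that, for every nonzero $P\in E(K)$,
the numbers $\deg x(P)$, $\deg y(P)$ and $(\sigma_P\cdot O)$ are at most
$c_1(n+g+s(P))$.
\end{lemma}
\begin{proof}
For $f$ in a finite extension $K'$ of $K$ put $h(f)=\deg_{K'}(f)/[K':K]$. This
does not depend on $K'$. The height of a sum, product or quotient is at most the
sum of the heights.

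Let $T$ be the union of $\Sigma$ and the set of poles of $P$. Let $e_1,e_2,e_3$
be the roots of $x^3+Ax+B$, choose $Q$ with $2Q=P$, and put $K'=K(E[2],Q)$.
Multiplication by $2$ is finite \'etale over $C\setminus T$, so $K'/K$ is
unramified outside $T$. At a place outside $T$ the point $Q$ does not reduce to
a $2$-torsion point, because $P$ does not reduce to zero. Therefore the
functions
$$u=\frac{x(Q)-e_1}{e_2-e_1},\qquad \lambda=\frac{e_3-e_1}{e_2-e_1}$$
take the values $0,1,\infty$ only above $T$. The Riemann--Hurwitz formula shows
that each of them is either constant or has height at most
$$2g-2+|T|\leq 15M+s(P).$$
By the duplication formula,
$$x(P)=e_1+(e_2-e_1)\,\frac{(u^2-\lambda)^2}{4u(u-1)(u-\lambda)} .$$
Since $h(e_i)\leq h(A)+h(B)\leq 10M$, this bounds $\deg x(P)$. The equation
(\ref{weier}) then bounds $\deg y(P)$. Finally, $2(\sigma_P\cdot O)$ is the
degree of the polar divisor of the section $x(P)\eta^2$ of $\omega^2$, and so it
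is at most $\deg x(P)+2g$.
\end{proof}

{\bf 3.2.} The following crude estimate will be used when $n$ is small.

\begin{lemma}\label{crude}
There is an absolute constant $c_2$ such that $|E_S|\leq c_2^{\,n+g+|S|}$.
\end{lemma}
\begin{proof}
Put $D=\lceil c_1(n+g+|S|)\rceil$. For $P\in E_S$, the sum $Z$ of the polar
divisors of $x(P)$ and $y(P)$ has degree at most $2D$ and is supported on
$S\cup\Sigma$. There are at most $2^{2D+|S|+|\Sigma|}$ such divisors. For a
given $Z$, the equation (\ref{weier}) is a system of equations of degree at most
$3$ on the space $H^0(C,\mathcal{O}(Z))^2$, whose dimension is at most $4D+2$.
By 2.2 the set of solutions is finite. By 2.4 it has at most $3^{4D+2}$
elements.
\end{proof}

\section{Construction of a jet differential}

{\bf 4.1.} Let $G=\sum_b g_b\,b$ be an effective divisor on $C$, and put
$\beta=\deg G$. For each $b$ we blow up, $g_b$ times in succession, the point
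over $b$ on the strict transform of $O$. Denote the resulting surface by $V_G$
and the strict transform of $O$ by $O_G$. We keep the notation $\pi$ for the
projection to $C$, and $\sigma_P$ for the section of $V_G$ defined by $P$.

A blow-up at a common point of two smooth curves lowers their local intersection
number by one. Hence $\sigma_P$ meets $O_G$ over $b$ if and only if the local
intersection number $(\sigma_P\cdot O)_b$ on $V$ exceeds $g_b$. We denote the
set of such $b$ by $T_G(P)$. In the proof of Theorem A we only need $G=0$, in
which case $|T_G(P)|=s(P)$.

{\bf 4.2.} Put $\gamma=2g-2$. Fix a point $b_0\in C$ and let $F=\pi^*(b_0)$. The
class $K_{V_G}+O_G$ is the pull-back of $K_V+O$, and $K_V$ is numerically
equivalent to $(n+\gamma)F$. The second Chern number of
$\Omega=\Omega^1_{V_G}(\log O_G)$ is the Euler characteristic of
$V_G\setminus O_G$. It follows that
\begin{equation}\label{chern}
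\begin{gathered}
c_1(\Omega)^2=n+2\gamma,\qquad c_2(\Omega)=12n+\beta+\gamma,\qquad
\chi(\mathcal{O}_{V_G})=n,\\
K_{V_G}\cdot c_1(\Omega)=n+\gamma,\qquad F\cdot c_1(\Omega)=1,\qquad
F\cdot K_{V_G}=0 .
\end{gathered}
\end{equation}
We write $H_r=1+\frac12+\cdots+\frac1r$.

\begin{proposition}\label{jet}
Let $r\geq 400$ and $\nu\geq 2g+1$ be integers such that
\begin{equation}\label{hyp}
\nu r^2\leq n,\qquad H_r^2\geq 42+4\beta/n .
\end{equation}
Then, for some $m$ with $1\leq m\leq r^6$, the bundle
$$\mathcal{E}_m=\mathcal{J}_{r,m}(V_G,O_G)\otimes\mathcal{O}(-\nu mF)$$
has a nonzero global section.
\end{proposition}
The rest of the section is devoted to the proof.

{\bf 4.3.} For $p,q\in\mathbb{Z}_{\geq 0}^r$ put
$$|p|=\sum_j p_j,\qquad |q|=\sum_j q_j,\qquad w(p,q)=\sum_j j\,(p_j+q_j).$$
Writing $w$ for $w(p,q)$, define
$$\varphi(p,q)=\frac{n+2\gamma}{2}\,|p|^2
-\frac{12n+\beta+\gamma}{2}\,(|p|-|q|)^2
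-\nu w|p|-\frac{n+\gamma}{2}\,|p|-(\nu+2)w .$$

\begin{lemma}\label{RR}
For every $m\geq 1$ we have
$\;h^0(\mathcal{E}_m)\geq\sum_{w(p,q)=m}\varphi(p,q)$.
\end{lemma}
\begin{proof}
Let $\alpha_1,\alpha_2$ be the Chern roots of $\Omega$. By 2.3 a), the Chern
roots of $\mathcal{E}_m$ are $|p|\alpha_1+|q|\alpha_2-\nu mF$, where $(p,q)$
runs over the pairs with $w(p,q)=m$. This set of pairs is stable under the
exchange of $p$ and $q$, and
$$(|p|\alpha_1+|q|\alpha_2)^2+(|q|\alpha_1+|p|\alpha_2)^2
=(|p|^2+|q|^2)\,c_1(\Omega)^2-2(|p|-|q|)^2\,c_2(\Omega).$$
Hence the Riemann--Roch formula and (\ref{chern}) give
\begin{equation}\label{euler}
\chi(\mathcal{E}_m)=\sum_{w(p,q)=m}\big(\varphi(p,q)+n+(\nu+2)m\big).
\end{equation}

Next, we estimate $h^2$. Put $\mathcal{J}=\mathcal{J}_{r,m}(V_G,O_G)$ and
$\mathcal{J}_C=\mathcal{J}_{r,m}(C,\emptyset)$. By Serre duality,
$$H^2(V_G,\mathcal{E}_m)^*=\mathrm{Hom}\big(\mathcal{J},K_{V_G}(\nu mF)\big).$$
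On the generic fiber $E$, the bundle $\Omega$ is an extension of the line bundle
$\Omega^1_E(\log 0)$, which has degree $1$, by the trivial line bundle
$\pi^*K_C$. By 2.3, the restriction of $\pi^*\mathcal{J}_C$ to $E$ is a
subbundle of $\mathcal{J}|_E$, and the quotient is a successive extension of
line bundles of positive degree. This quotient has no nonzero maps to
$K_{V_G}(\nu mF)|_E\simeq\mathcal{O}_E$. Thus a homomorphism
$\mathcal{J}\to K_{V_G}(\nu mF)$ is determined by its restriction to
$\pi^*\mathcal{J}_C$. Since $\pi_*K_{V_G}=K_C\otimes\omega$, we obtain
$$h^2(\mathcal{E}_m)\leq
h^0\big(C,\mathcal{J}_C^*\otimes K_C\otimes\omega(\nu m\,b_0)\big).$$
The bundle on the right is a successive extension of line bundles of degree
$n+\nu m+(1-l)\gamma$, with $1\leq l\leq m$. As $\gamma\geq-2$, each of them has
at most $n+(\nu+2)m$ independent sections. Their number is the number of
$q$ with $w(0,q)=m$, so it is at most the number of terms in (\ref{euler}). The
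lemma now follows from the inequality $h^0\geq\chi-h^2$.
\end{proof}

{\bf 4.4.} To find a suitable $m$ we average over all weights.

\begin{lemma}\label{average}
Under the assumptions of Proposition \ref{jet}, the sum
$\sum_{w(p,q)=m}\varphi(p,q)$ is positive for some $m$ with $1\leq m\leq r^6$.
\end{lemma}
\begin{proof}
Put $L=r^2$ and $H=H_r$. Give the pair $(p,q)$ a probability proportional to
$\exp(-w(p,q)/L)$, and denote the expectation by $\mathbf{E}$. The variables
$p_j,q_j$ are independent. Each of $p_j,q_j$ is distributed as the integer part
of an exponential variable of mean $L/j$. Consequently
$$\frac Lj-1\leq\mathbf{E}\,p_j\leq\frac Lj,\qquad
\mathrm{Var}\,p_j=\frac{1}{4\sinh^2(j/2L)}\leq\frac{L^2}{j^2},\qquad
\mathbf{E}\,p_j^3\leq\frac{6L^3}{j^3}.$$
Since $\sum_j j^{-2}<1.65$, it follows that
$$L\Big(H-\frac1r\Big)\leq\mathbf{E}\,|p|\leq LH,\qquad
\mathbf{E}\,|p|^2\leq 2L^2H^2,\qquad
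\mathbf{E}\,(|p|-|q|)^2\leq 3.3\,L^2,$$
$$\mathbf{E}\,w\leq 2rL,\qquad \mathbf{E}\,w^2\leq 5r^2L^2,\qquad
\mathbf{E}\,w^3\leq 48\,r^3L^3 .$$
For the last estimate we used Minkowski's inequality.

Note that $|\gamma|\leq 2\nu\leq 2n/r^2$, and that $H/r<0.018$ because
$r\geq 400$. The terms of $2\varphi$ are now estimated as follows:
\begin{align*}
(n+2\gamma)\,\mathbf{E}\,|p|^2
 &\geq nL^2(1-4/r^2)(H-1/r)^2\geq nL^2(H^2-0.04),\\
(12n+\beta+\gamma)\,\mathbf{E}\,(|p|-|q|)^2
 &\leq nL^2(39.7+3.3\,\beta/n),\\
2\nu\,\mathbf{E}\,(w|p|)
 &\leq 2\sqrt{10}\,\nu rHL^2\leq 0.12\,nL^2,\\
(n+\gamma)\,\mathbf{E}\,|p|+2(\nu+2)\,\mathbf{E}\,w
 &\leq 2nLH+12\,\nu rL\leq 0.01\,nL^2 .
\end{align*}
Together with (\ref{hyp}) this gives
$$\mathbf{E}\,\varphi\geq\frac{nL^2}{2}\,\big(H^2-40-3.3\,\beta/n\big)\geq nL^2 .$$
On the other hand, $\varphi\leq nw^2$ everywhere. So the pairs with $w>r^6$
contribute to $\mathbf{E}\,\varphi$ at most
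$$n\,r^{-6}\,\mathbf{E}\,w^3\leq 48\,nL^2/r<nL^2 .$$
Hence the contribution of the pairs with $w\leq r^6$ is positive. The
probability of a pair depends only on $w$, and $\varphi(0,0)=0$. The lemma
follows.
\end{proof}
Lemmas \ref{RR} and \ref{average} prove Proposition \ref{jet}.

\section{Construction of the differential equation}

{\bf 5.1.} Fix a non-constant function $t\in K$. For $f\in K$ we write $f'$ and
$f^{(j)}$ for the derivatives with respect to $t$.

\begin{proposition}\label{ode}
Let $s\geq 0$ and $r\geq 400$ be integers, put $\nu=2g+s+1$, and assume
(\ref{hyp}). Then there is a nonzero polynomial $\Phi\in K[X_0,\dots,X_r]$ of
degree at most $8r^6$ such that
$$\Phi\big(x(P),x(P)',\dots,x(P)^{(r)}\big)=0$$
for every $P\in E(K)$ with $2P\neq 0$ and $|T_G(P)|\leq s$.
\end{proposition}
\begin{proof}
Let $\psi$ be a nonzero section of $\mathcal{E}_m$, with $1\leq m\leq r^6$, as
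in Proposition \ref{jet}. Let $P$ be as in the statement, and put $T=T_G(P)$. By
2.3 b), $\sigma_P^*\psi$ is a section of
$\mathcal{J}_{r,m}(C,T)(-\nu m\,b_0)$. This bundle is a successive extension of
line bundles of degree
$$l\,(2g-2+|T|)-\nu m<0,\qquad 1\leq l\leq m .$$
Therefore
\begin{equation}\label{vanish}
\sigma_P^*\psi=0 .
\end{equation}

We now write (\ref{vanish}) in coordinates. At the points of the generic fiber
which lie outside $E[2]$, the forms $dt$ and $dx$ are a basis of $\Omega$. Thus
$\psi$ is a nonzero polynomial of weight $m$ in the variables $d^jt$, $d^jx$
$(1\leq j\leq r)$, whose coefficients are regular functions on
$E\setminus E[2]$. Let us bound their poles.

At the origin of $E$, a basis of $\Omega$ is given by $dt$ and $d\log x$. Each
$d^j\log x$ is a polynomial in the $d^ix/x$ with integer coefficients. Hence the
coefficients of $\psi$ are regular at the origin.

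At the other points of $E[2]$, a basis is given by $dt$ and $dy$. Differentiating
(\ref{weier}) we see, by induction on $j$, that $y^{2j-1}d^jy$ is a polynomial
in the $d^it$, $d^ix$ with coefficients in $K[x]$. Hence the coefficients of
$y^{2m}\psi$ are regular at these points. So all coefficients of $y^{2m}\psi$
lie in $K[x,y]$ and have a pole of order at most $6m$ at the origin.

By the chain rule, for $f\in K$ we have
$$d^jf=\sum_{i=1}^{j}b_{j,i}(dt,\dots,d^jt)\,f^{(i)},$$
where the $b_{j,i}$ are universal polynomials with integer coefficients and
$b_{j,j}=(dt)^j$. Substitute $\sum_i b_{j,i}X_i$ for $d^jx$ in $y^{2m}\psi$. The
substitution is triangular, with nonzero diagonal entries, so the result is
nonzero. Regard it as a polynomial in $dt,\dots,d^rt$, and choose one of its
nonzero coefficients. This coefficient has the form
$$\Psi_0+y\Psi_1,\qquad \Psi_0,\Psi_1\in K[x,X_1,\dots,X_r].$$
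It has degree at most $m$ in $X_1,\dots,X_r$, and the bound on the pole at the
origin is preserved.

The variables $dt,\dots,d^rt$ are algebraically independent over $K$ in the
algebra of jet differentials of $C$. Hence (\ref{vanish}) implies that
$\Psi_0+y\Psi_1$ vanishes when we put $(x,y)=P$ and $X_i=x(P)^{(i)}$. Now take
$$\Phi=\Psi_0^2-(x^3+Ax+B)\,\Psi_1^2,$$
and rename $x$ as $X_0$. This polynomial is the norm of a nonzero element of
$K(E)[X_1,\dots,X_r]$, so it is nonzero. Its degree is at most $6m$ in $X_0$,
and at most $2m$ in the other variables taken together.
\end{proof}

{\bf 5.2. Remark.} We make no claim about the heights of the coefficients of
$\Phi$. They play no role in what follows.

\section{Rational solutions of a differential equation}

{\bf 6.1.} Recall that $M=n+g$.

\begin{proposition}\label{count}
Let $r,\delta,D\geq 1$ be integers, and let $\Phi\in K[X_0,\dots,X_r]$ be a
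nonzero polynomial of degree at most $\delta$. Let $\mathcal{S}$ be the set of
points $(x,y)\in E(K)$ such that
$$y\neq 0,\qquad \deg x\leq D,\qquad \deg y\leq D,\qquad
\Phi(x,x',\dots,x^{(r)})=0 .$$
Put $\ell=6(D+g)+10M+r+1$. Then
$\;|\mathcal{S}|\leq 3\delta^2(3\delta\ell^2)^r$.
\end{proposition}
The proof is given in 6.2--6.5. By 2.2, the set $\mathcal{S}$ is finite.

{\bf 6.2. Reduction to nonsingular solutions.} Put $\Phi_0=\Phi$. As long as
$\Phi_i\notin K$, let $\Phi_{i+1}$ be the partial derivative of $\Phi_i$ with
respect to the variable of largest index which occurs in it. Since the
characteristic is $0$, after at most $\delta$ steps we arrive at a nonzero
element of $K$. So for each point of $\mathcal{S}$ there is an $i$ such that
$\Phi_i$ vanishes at $(x,x',\dots,x^{(r)})$ and $\Phi_{i+1}$ does not.

Fix $i$, and let $\mathcal{S}_i$ be the corresponding subset of $\mathcal{S}$.
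It is enough to show that
\begin{equation}\label{piece}
|\mathcal{S}_i|\leq 3\delta\,(3\delta\ell^2)^r .
\end{equation}
Write $R=\Phi_i$, let $X_\rho$ be the last variable occurring in $R$, and put
$R_j=\partial R/\partial X_j$. Thus $\Phi_{i+1}=R_\rho$. If $\rho=0$, there are
at most $\delta$ values of $x$, and (\ref{piece}) is clear. From now on we
assume that $\rho\geq 1$ and that $\mathcal{S}_i$ is not empty.

Choose $b\in C$ such that $\tau=t-t(b)$ is a local parameter at $b$, and such
that $A$, $B$ and the coefficients of $R$ are regular at $b$. Since
$\mathcal{S}_i$ is finite, we can also require the following for every
$(x,y)\in\mathcal{S}_i$: the functions $x$ and $y$ are regular at $b$, and
$y\,R_\rho(x,\dots,x^{(\rho)})$ does not vanish at $b$.

{\bf 6.3. Formal solutions.} Let $Y$ be a new variable, and put
$\Theta=YR_\rho$. Extend $d/dt$ to a derivation $\partial$ of the ring
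$$\mathcal{A}=\mathcal{O}_{C,b}[X_0,\dots,X_\rho,Y,\Theta^{-1}]$$
by the formulas
$$\partial X_j=X_{j+1}\quad (j<\rho),\qquad
\partial X_\rho=-\frac{1}{R_\rho}\Big(R_t+\sum_{j<\rho}X_{j+1}R_j\Big),$$
$$\partial Y=\frac{(3X_0^2+A)X_1+A'X_0+B'}{2Y}.$$
Here $R_t$ is obtained by differentiating the coefficients of $R$.

We have $\deg\Theta\leq\delta$. The derivation $\Theta\partial$ preserves
polynomials, and raises their degree by at most $\delta+1$. For a polynomial $U$,
$$\partial\Big(\frac{U}{\Theta^{2j}}\Big)=
\frac{\Theta\cdot(\Theta\partial U)-2j\,U\cdot(\Theta\partial\Theta)}
{\Theta^{2j+2}} .$$
By induction, $\Theta^{2j}\partial^jX_0$ and $\Theta^{2j}\partial^jY$ are
polynomials of degree at most $3\delta j+1$. In particular,
\begin{equation}\label{degree}
\Theta^{2\ell}\partial^jX_0\ \hbox{ and }\ \Theta^{2\ell}\partial^jY\
\hbox{ are polynomials of degree}\leq 3\delta\ell\ \hbox{ for } j<\ell .
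\end{equation}

Let $W\subset\mathbb{A}_k^{\rho+2}$ be defined by the equations $R=0$ and
$Y^2=X_0^3+AX_0+B$, with the coefficients evaluated at $b$. By the choice of
$b$, the first equation is nontrivial. The set $W$ is finite over the
hypersurface in $\mathbb{A}_k^{\rho+1}$ defined by this equation. Hence
$\dim W=\rho$ and $\deg W\leq 3\delta$. Let $W^\circ\subset W$ be the open
subset where $\Theta\neq 0$.

For $z\in W^\circ$, the Taylor expansion
$$f\longmapsto\sum_{j\geq 0}(\partial^jf)(b,z)\,\frac{\tau^j}{j!}$$
is a ring homomorphism $\mathcal{A}\to k[[\tau]]$. On $\mathcal{O}_{C,b}$ it is
the usual expansion at $b$. Denote the images of $X_0$ and $Y$ by $x_z$ and
$y_z$. The element $Y^2-X_0^3-AX_0-B$ is killed by $\partial$ and vanishes at
$(b,z)$. Therefore
\begin{equation}\label{formal}
y_z^2=x_z^3+Ax_z+B .
\end{equation}

A point $(x,y)\in\mathcal{S}_i$ defines a homomorphism
$\mathcal{A}\to\mathcal{O}_{C,b}$ with $X_j\mapsto x^{(j)}$ and $Y\mapsto y$.
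Differentiating the two equations satisfied by $(x,y)$, we see that this
homomorphism commutes with the derivations. So $x_z$ and $y_z$ are the
expansions of $x$ and $y$ at $b$, where
$$z=\big(x(b),\dots,x^{(\rho)}(b),y(b)\big)\in W^\circ .$$
In particular, the map $\mathcal{S}_i\to W^\circ$ so defined is injective.

{\bf 6.4. The rationality condition.} Choose a point $b_1\neq b$ of $C$, and put
$$\Lambda=H^0\big(C,\mathcal{O}((D+g)b_1)\big).$$
Then $2\dim\Lambda\leq\ell$. By Riemann--Roch, every function of degree at most
$D$ is a quotient of two elements of $\Lambda$.

Let $Z\subset W^\circ$ be the set of all $z$ such that, both for $f=x_z$ and for
$f=y_z$, the linear map
\begin{equation}\label{linear}
\Lambda\oplus\Lambda\longrightarrow k[[\tau]]/(\tau^\ell),\qquad
(u,v)\longmapsto vf-u
\end{equation}
has a nonzero kernel. The image of $\mathcal{S}_i$ lies in $Z$.

\begin{lemma}\label{finite}
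The set $Z$ is finite.
\end{lemma}
\begin{proof}
Let $z\in Z$, and let $(u,v)$ be a nonzero element of the kernel for $f=x_z$. A
nonzero element of $\Lambda$ vanishes at $b$ to order at most $D+g<\ell$. Hence
$v\neq 0$. The function $\widetilde x=u/v$ has degree at most $D+g$ and agrees
with $x_z$ modulo $\tau^{\ell-D-g}$. In the same way we obtain $\widetilde y$
from $y_z$.

The function $\widetilde y^2-\widetilde x^3-A\widetilde x-B$ has degree at most
$5(D+g)+10M$. By (\ref{formal}) it vanishes at $b$ to order at least
$$\ell-D-g=5(D+g)+10M+r+1 .$$
So it is zero, and $(\widetilde x,\widetilde y)$ is a point of $E(K)$ with
coordinates of bounded degree. By 2.2 there are finitely many such points.
Finally, $\ell-D-g>\rho$, so that
$z=(\widetilde x(b),\dots,\widetilde x^{(\rho)}(b),\widetilde y(b))$ is
determined by this point.
\end{proof}

{\bf 6.5. End of the proof.} Multiply the matrices of the two maps
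(\ref{linear}) by $\Theta(b,z)^{2\ell}$. By (\ref{degree}), their entries become
polynomials in $z$ of degree at most $3\delta\ell$. Their maximal minors
therefore have degree at most $3\delta\ell^2$. Let $\overline Z\subset W$ be the
common zero set of these minors.

The set $Z=\overline Z\cap W^\circ$ is open in $\overline Z$, and it is finite by
Lemma \ref{finite}. Hence each of its points is an irreducible component of
$\overline Z$. By 2.4,
$$|\mathcal{S}_i|\leq|Z|\leq 3\delta\,(3\delta\ell^2)^\rho .$$
This gives (\ref{piece}), and Proposition \ref{count} is proved.

\section{Proof of Theorem A}

{\bf 7.1.} Take $G=0$, $r=400$ and $\nu=2g+s+1$. The first inequality in
(\ref{hyp}) is the assumption of the theorem. The second holds because
$H_{400}>6.5$. Let $\Phi$ be the polynomial given by Proposition \ref{ode}. Its
degree is at most the absolute constant $\delta=8\cdot 400^6$.

Let $P\neq 0$ be a point with $s(P)\leq s$. Since $g+s\leq n$, Lemma
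\ref{height} shows that its coordinates have degree at most
$D=\lceil 2c_1n\rceil$. So either $P$ has order $2$, or it belongs to the set
$\mathcal{S}$ of Proposition \ref{count}. In that proposition $\ell=O(n)$, with
an absolute implied constant. Hence the number of points is at most
$$3+3\delta^2(3\delta\ell^2)^{400}=O(n^{800}).$$
This proves Theorem A.

{\bf 7.2. Proof of Corollary 1.5.} If $n\geq 160000\,(2g+|S|+1)$, we apply
Theorem A with $s=|S|$. Otherwise $n+g+|S|=O(g+|S|+1)$, and we apply Lemma
\ref{crude}.

\section{Proof of Theorem B}

{\bf 8.1.} In this section the implied constants depend only on $g$. By Lemma
\ref{crude} we may assume that $N$ is sufficiently large in terms of $g$. Put
$$\kappa=\Big\lfloor\frac{\log N}{10}\Big\rfloor .$$
We have to show that
\begin{equation}\label{goal}
|E_S|\leq\exp\big(O(N\log\kappa/\kappa)\big).
\end{equation}
By Lemma \ref{height} there is an integer $c_3\geq 1$, depending only on $g$,
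such that
\begin{equation}\label{contact}
(\sigma_P\cdot O)\leq c_3N\qquad\hbox{for all } P\in E_S .
\end{equation}

{\bf 8.2. The case $n\leq N/\kappa$.} By (\ref{shioda}) and (\ref{contact}), the
image of $E_S$ in the Mordell--Weil lattice lies in a ball of radius
$O(\sqrt N)$. By (\ref{lang}), distinct points of the lattice are at distance at
least $\sqrt{\mu(g)n}$. We compare volumes, and use the bounds of 2.2 for the
rank and the torsion. This gives
$$|E_S|\leq 2^{12n}\Big(1+O\big(\sqrt{N/n}\,\big)\Big)^{10n+2g}
\leq\exp\big(O(n\log(N/n))\big).$$
The function $n\log(N/n)$ is increasing in $n$ for $n\leq N/3$. Hence
(\ref{goal}) holds.

{\bf 8.3. The case $n>N/\kappa$.} To a point $P\in E_S$ we attach the divisor
$$G_P=\sum_{b\in S}\max\big(\kappa,(\sigma_P\cdot O)_b\big)\,b .$$
By 4.1, the set $T_{G_P}(P)$ is empty. By (\ref{contact}), for large $N$ we have
$$\deg G_P\leq(\kappa+c_3)N\leq 2\kappa N .$$

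First, we count the divisors which arise. The divisor $G_P$ is determined by the
set of points $b\in S$ with $(\sigma_P\cdot O)_b>\kappa$, together with the
intersection numbers at these points. By (\ref{contact}), this set has
$i\leq c_3N/\kappa$ elements, and the sum of the intersection numbers is at most
$c_3N$. So the number of divisors is at most
\begin{equation}\label{patterns}
\sum_{i\leq c_3N/\kappa}\binom{N}{i}\binom{c_3N}{i}
\leq\bigg(\sum_{i\leq c_3N/\kappa}\binom{c_3N}{i}\bigg)^2
\leq(e\kappa)^{2c_3N/\kappa}.
\end{equation}

Next, fix one such divisor $G$, and let $\beta$ be its degree. Then
$\beta/n\leq 2\kappa^2$. Take $s=0$, $\nu=2g+1$ and
$r=\lceil e^{3\kappa}\rceil$, so that $r\leq 2N^{3/10}$. For large $N$ we have
$r\geq 400$, and
$$\nu r^2\leq 4\nu N^{3/5}\leq N/\kappa<n,\qquad
H_r^2\geq 9\kappa^2\geq 42+8\kappa^2\geq 42+4\beta/n .$$
Thus (\ref{hyp}) holds. By Proposition \ref{ode}, all points $P\in E_S$ with
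$G_P=G$ and $2P\neq 0$ satisfy one differential equation of order at most $r$
and degree at most $\delta=8r^6$. By Lemma \ref{height} we can apply Proposition
\ref{count} with $D=O(N)$, and then $\ell=O(N)$. Hence the number of points with
$G_P=G$ is at most
$$3+3\delta^2(3\delta\ell^2)^r\leq\exp\big(O(N^{3/10}\log N)\big).$$
Multiplying this by (\ref{patterns}), we obtain (\ref{goal}). Theorem B is
proved.

{\bf 8.4. Proof of Corollary 1.7.} Let $C=\mathbb{P}^1$, and let $A$ and $B$ now
be the polynomials in the statement. The curve is not constant, so $n\geq 1$.
The polynomials $A$ and $B$ define a Weierstrass model over $\mathbb{P}^1$ with
line bundle $\mathcal{O}(\lceil d/4\rceil)$. Hence $n\leq\lceil d/4\rceil$.

Let $S$ consist of $\infty$ and the points $a\in k$ for which $(t-a)^4\mid A$
and $(t-a)^6\mid B$. Then $|S|\leq 1+d/4$. Outside $S$ the equation is minimal,
so every polynomial solution is an $S$-integral point. Part a) follows from
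Theorem B, or from Lemma \ref{crude} if $n+|S|<3$. In part b) we have
$S=\{\infty\}$, and the assertion follows from Corollary 1.5.

\end{document}
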